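\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sds}{s\tfrac{\mathrm d}{\mathrm ds}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\swapnumbers
\theoremstyle{plain}
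\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\title[The noncommutative bilinear Hilbert transform]{The noncommutative bilinear Hilbert transform and Carleson operator beyond the local $L^2$ range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bilinear Hilbert transform is bounded on H\"older triples of noncommutative $L^p$ spaces, for exponents in an open hexagon that contains the open local $L^2$ triangle and crosses each of its sides. The bounds hold for every semifinite von Neumann algebra, are uniform in the parameters, and also cover the triangular Hilbert transform. In contrast with the scalar theory, a general multiplier with the same singularity can be unbounded as soon as one exponent is below $2$. As an application we obtain a noncommutative Carleson--Hunt theorem below $L^2$: the partial Fourier sums of an operator-valued $L^p$ function satisfy the weak type maximal inequality and converge bilaterally almost uniformly for $p>3/2$, and satisfy the strong type maximal inequality for $p>5/3$.
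\end{abstract}

\maketitle

\section{Introduction}
The basic modulation invariant bilinear singular integrals are dual to the forms
\begin{equation}\label{eq:form}
\Lambda_\beta(f_1,f_2,f_3)=\int_{\R^d}\mathrm{p.v.}\!\int_\R \tau\big(f_1(x+\beta_1t)f_2(x+\beta_2t)f_3(x+\beta_3t)\big)\frac{\mathrm dt}{t}\ud x,
\end{equation}
where $\beta_1,\beta_2,\beta_3\in\R^d$. Classically the functions are scalar and $\tau$ is the identity. The case $d=1$ is then the bilinear Hilbert transform, which Lacey and Thiele \cite{LT1,LT2} bounded for all H\"older triples
\begin{equation}\label{eq:holder}
1<p_1,p_2,p_3<\infty,\qquad \tfrac1{p_1}+\tfrac1{p_2}+\tfrac1{p_3}=1.
\end{equation}
The part of this set where all $p_j>2$ is called the local $L^2$ range. The case $d=2$ is the triangular Hilbert transform, bounded only recently, at the point $(3,3,3)$, in \cite{O1}.

In this article $\tau$ is a normal semifinite faithful trace on a von Neumann algebra $\calM$, and $f_j$ takes values in $L^{p_j}(\calM)$. The Schatten classes $S^{p_j}$ are the model example. Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV1,DLMV2} showed that bilinear Calder\'on--Zygmund operators extend to any triple of UMD spaces, and so to $L^{p_j}(\calM)$ for all exponents \eqref{eq:holder}. We study the same question for \eqref{eq:form}.

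\subsection{Main results}
Banach-valued bounds for the bilinear Hilbert transform outside the class of lattices were obtained by the same four authors \cite{DLMV3} and by Amenta and Uraltsev \cite{AU}, after the Walsh case of Hyt\"onen, Lacey and Parissis \cite{HLP}. For noncommutative $L^p$ spaces these theorems require $\sum_j1/\max(p_j,p_j')>1$, which no H\"older triple satisfies. In the negative direction, Caspers, Krishnaswamy-Usha and Vos \cite{CKV} showed that the estimates fail when the target space is $L^1(\R;S^1)$. Our first theorem gives bounds for H\"older triples.

\begin{thm}\label{thm:BHT}
Suppose that the exponents \eqref{eq:holder} satisfy
\begin{equation}\label{eq:hex}
\frac2{p_j}+\frac3{p_k}>1\qquad\text{for all } j\ne k.
\end{equation}
Then, with a constant that depends only on the exponents,
\[
|\Lambda_\beta(f_1,f_2,f_3)|\lesssim\prod_{j=1}^3\|f_j\|_{L^{p_j}(\R^d;L^{p_j}(\calM))}
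\]
for all $f_j\in\mathcal S(\R^d)\otimes e\calM e$ and all projections $e$ of finite trace.
\end{thm}

In the coordinates $1/p_j$, the region \eqref{eq:hex} is the open hexagon whose vertices are the permutations of $(\frac12,\frac12,0)$ and $(\frac35,\frac15,\frac15)$. It contains all triples with $2\le p_j<\infty$, and it allows one exponent to approach $5/3$.

The passage below $2$ is the main point. For $d=1$, write
\[
\Lambda_m(f_1,f_2,f_3)=\int_{\xi_1+\xi_2+\xi_3=0}m(\xi)\,\tau\big(\widehat f_1(\xi_1)\widehat f_2(\xi_2)\widehat f_3(\xi_3)\big)\ud\xi.
\]
The form \eqref{eq:form} corresponds to $m(\xi)=\sgn(\beta\cdot\xi)$. Time-frequency analysis treats this symbol together with all others that satisfy
\begin{equation}\label{eq:class}
|\partial^\alpha m(\xi)|\lesssim_\alpha|\beta\cdot\xi|^{-|\alpha|}\qquad\text{for all }\alpha,
\end{equation}
both in the scalar case \cite{MTT} and in \cite{DLMV3}. No argument that applies to this whole class can prove Theorem \ref{thm:BHT}.

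\begin{thm}\label{thm:counter}
Let $\beta_1,\beta_2,\beta_3\in\R$ be distinct, and suppose that one of the exponents \eqref{eq:holder} is less than $2$. There is a multiplier $m$ satisfying \eqref{eq:class} such that $\Lambda_m$ is unbounded on $\prod_jL^{p_j}(\R;S^{p_j})$.
\end{thm}

\subsection{Tools and techniques}
We deduce Theorem \ref{thm:BHT} from an estimate for a trilinear triangular truncation, Theorem \ref{thm:restricted}. The truncation is an integral over scales of cyclic traces of three operators, as in Kova\v c--Thiele--Zorin-Kranich \cite{KTZ}. We use the key idea of \cite{O1,O2}: at each vertex of the triangle one joins the two incident operators into a row, and the Hessian of a convex trace function of this row both telescopes in the scale and controls the cyclic trace. Such telescoping goes back to Kova\v c \cite{Ko} and, with Gaussians, to Durcik \cite{Du}. The unweighted case of Section \ref{sec:vertex} is a variant of this argument with a logarithmic energy. In Section \ref{sec:local} we refine it to cover the local $L^2$ range.

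Section \ref{sec:beyond} contains the main new argument. We dominate the supports of the input of smallest rank by operator weights, built with the algorithm of Rubio de Francia \cite{RdF}, and differentiate covariantly with respect to these weights. This resembles the adapted martingale differences in the $T(b)$ theorem \cite{CJS}. The covariant terms gain a power of the rank, by the joint convexity of $f^*\rho^{-1}f$. The remaining terms are integrated by parts against the Hilbert transform of the weight. That step uses the exact form of the symbol, and it has no counterpart for the class \eqref{eq:class}.

\subsection{Applications to Fourier series}
Let $S_nf$ be the symmetric partial Fourier sums of $f\colon\T\to L^p(\calM)$. The Banach-valued Carleson theorem \cite{HL}, now known in all UMD spaces \cite{UMD}, controls $\sup_n\|S_nf(x)\|_{L^p(\calM)}$. The noncommutative Carleson problem asks instead for a maximal inequality in the sense of \cite{JX}, where the supremum is taken inside the norm. See \cite{CXY,HWW} for such inequalities for Fej\'er, Bochner--Riesz and other means.

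\begin{thm}\label{thm:Carleson}
Let $f$ be a self-adjoint element of $L^p(L^\infty(\T)\bar\otimes\calM)$.
\begin{enumerate}
\item If $5/3<p<\infty$, there is $w\ge0$ with $\|w\|_p\lesssim_p\|f\|_p$ and $-w\le S_nf\le w$ for all $n$.
\item If $3/2<p<\infty$ and $t>0$, there is a projection $e$ such that $1-e$ has trace at most $t$ and $\sup_n\|e(S_nf)e\|_\infty\lesssim_pt^{-1/p}\|f\|_p$.
\end{enumerate}
Consequently, $S_nf\to f$ bilaterally almost uniformly for every $f\in L^p$, $3/2<p<\infty$: there are projections $e$, with $1-e$ of arbitrarily small trace, such that $\|e(S_nf-f)e\|_\infty\to0$.
\end{thm}

We do not know whether Theorem \ref{thm:BHT} holds for all exponents \eqref{eq:holder}, or Theorem \ref{thm:Carleson} for all $p>1$. The thresholds above are what our method gives, and we do not claim that they are sharp.

\section{Definitions and preliminaries}

\subsection{The trilinear triangular truncation}
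Let $\calN$ be a von Neumann algebra with a finite normal faithful trace $\tau$, not necessarily normalized. We write $\|\cdot\|$ for the operator norm and $\rk A$ for the trace of the support of $|A|$. Let $X,Y,Z\in\calN$ be self-adjoint with finite spectra and spectral projections $E^X_\xi,E^Y_\eta,E^Z_\zeta$. Define
\[
\Lambda(A,B,C)=\sum_{\xi,\eta,\zeta}\sgn(\xi+\eta+\zeta)\,\tau(E^X_\xi AE^Y_\eta BE^Z_\zeta C).
\]
Implicit constants never depend on $\calN,\tau,X,Y,Z$. For self-adjoint operators, $S\lesssim T$ refers to the operator order.

\begin{thm}\label{thm:restricted}
Let $A,B,C\in\calN$ be contractions whose ranks are bounded, in some order, by $n_1\le n_2\le n_3$. For every $\eps>0$,
\[
|\Lambda(A,B,C)|\lesssim_\eps(n_3/n_1)^\eps\min\big\{n_1^{1/2}n_2^{1/2},\ n_1^{2/3}n_3^{1/3}\big\}.
\]
\end{thm}

The first bound is proved in Section \ref{sec:local} and the second in Section \ref{sec:beyond}. The class of forms $\Lambda$ is invariant under cyclic permutations. It is also invariant under the reflection
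\begin{equation}\label{eq:reflect}
(A,B,C;X,Y,Z)\mapsto(B^*,A^*,C^*;-Z,-Y,-X),
\end{equation}
which preserves $|\Lambda|$.

\subsection{Heat extensions and weights}\label{sec:weights}
Let $g_s$ be the centered Gaussian density of variance $s$. For $w\in\calN$ set
\[
w(a,s)=\int_\R e^{ihZ}we^{-ihZ}g_s(h-a)\ud h,\qquad
\wt w=-i\sum_{\zeta,\zeta'}\sgn(\zeta-\zeta')E^Z_\zeta wE^Z_{\zeta'},
\]
and $w_s=w(0,s)$. We often write $w$ for its heat extension $w(a,s)$. \emph{All derivatives in a center are normalized:} $\partial_a$, or a dot, means $\sqrt s\,\mathrm d/\mathrm da$. With $\Box=\sds-\frac12\partial_a^2$ we have $\Box w=0$ and $\Box(fh)=(\Box f)h+f\Box h-\dot f\dot h$. Hence, if $\rho$ is positive and invertible, $\Box\rho=\Box f=0$ and $\kappa=\rho^{-1}f$, then
\begin{equation}\label{eq:quotient}
\Box\kappa=\rho^{-1}\dot\rho\,\dot\kappa,\qquad \Box(f^*\rho^{-1}f)=-\dot\kappa^*\rho\,\dot\kappa.
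\end{equation}

We quote two theorems, both for $1<p<\infty$. The first is that $\|\wt y\|_p\lesssim_p\|y\|_p$, see \cite{Ra,PX}. The second is the maximal ergodic theorem of Junge and Xu \cite{JX}, applied to the symmetric Markov semigroup $y\mapsto y_s$: for $y\ge0$ there is $y'\in L^p(\calN)$ with $y_s\le y'$ for all $s$ and $\|y'\|_p\lesssim_p\|y\|_p$. Fix $0<\eps<1$. Constants may depend on $\eps$.

\begin{lem}\label{lem:RdF}
For every projection $e$ with $\tau(e)\le1$ there is $w\in\calN$ such that
\[
w\ge e,\qquad\|w\|_{1+\eps}\le3,\qquad \pm\wt w\lesssim w,\qquad w_s\lesssim w\quad\text{for all }s>0.
\]
\end{lem}

\begin{proof}
For positive $y\in\calN$ take $y'$ as above with $p=1+\eps$. Let $q=1_{[0,\|y\|]}(y')$ and $y^\sharp=2qy'q+2\|y\|(1-q)+|\wt y|$. Then $y^\sharp\in\calN$ dominates $\pm\wt y$ and every $y_s$, and $\|y^\sharp\|_p\le C_0\|y\|_p$. Put $y^{(0)}=e$ and $y^{(j+1)}=(y^{(j)})^\sharp/2C_0$, so that $\|y^{(j)}\|_p\le2^{-j}$. If $Z$ has $n$ eigenvalues, choose $J\ge1$ with $2^J\ge n$ and set
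\[
w=\sum_{j<J}y^{(j)}+n\sum_\zeta E^Z_\zeta y^{(J)}E^Z_\zeta.
\]
The last term commutes with $Z$, dominates $y^{(J)}$, and has $L^p$ norm at most $1$. The claims follow.
\end{proof}

Given such a $w$ and $N\ge1$, let $\rho=1+Nw$. Choose a constant $c_0>0$ with $\pm c_0\wt w\le w/2$. We call $\rho$, $\rho+1$ and $\rho+c_0\wt\rho$ the \emph{basic weights}. They are comparable to $\rho$, and their span contains $1$ and $\wt\rho$.

A \emph{coefficient} is a smooth function of the form $\sfr(a,s)=e^{iaZ}\sfr(0,s)e^{-iaZ}$. We write $\sfr^\flat=\rho^{-1/2}\sfr\rho^{-1/2}$, with all factors evaluated at $(a,s)$. We say that $\sfr$ is \emph{bounded} if $\|\sfr^\flat\|\lesssim1$, and \emph{small} if in addition
\[
\int_0^\infty\|\sfr^\flat\|_2^2\frac{\mathrm ds}s\lesssim N^{1+\eps}.
\]
For a function $m$ on $\R$, let $m[w]$ be the coefficient $\sum m(\sqrt s(\zeta-\zeta'))e^{ia(\zeta-\zeta')}E^Z_\zeta wE^Z_{\zeta'}$.

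\begin{lem}\label{lem:small}
For $v>0$ and $h\in\R$,
\begin{equation}\label{eq:harnack}
\rho(h\sqrt s,vs)\lesssim_v(1+|h|)\rho_s\lesssim(1+|h|)(1+Nw).
\end{equation}
If $\sfp$ is a basic weight and $m(t)=te^{-t^2/4}\int\psi(h)e^{ith}\ud h$ with $\int(1+|h|)|\psi(h)|\ud h<\infty$, then $m[\sfp]$ is small. In particular, $\partial_a^j\sfp$ is small for each $j\ge1$.
\end{lem}

\begin{proof}
With $r=2(1+v)(1+h^2)s$ we have $g_{vs}(\cdot-h\sqrt s)\lesssim_v(1+|h|)g_r$, and $\rho_r=(\rho_{r-s})_s\lesssim\rho_s$. This gives \eqref{eq:harnack}.

Since $\pm\dot\sfp(0,s)\lesssim\sfp_{2s}\lesssim\rho_s$, the coefficient $\dot\sfp$ is bounded. Write $\sfp=c(1+y)$ with $c\in\{1,2\}$ and $0\le y\le2Nw$, and let $\phi(t)=t-\log(1+t)$. Since $\tau\phi(y(a,s))$ does not depend on $a$,
\[
\sds\,\tau\phi(y_s)=-\tfrac12\|\sfp^{-1/2}\dot\sfp\,\sfp^{-1/2}\|_2^2.
\]
As $0\le\phi(t)\le t^{1+\eps}$, integration shows that $\dot\sfp$ is small. Finally, $m[\sfp](0,s)$ is a constant multiple of $\int\psi(h)\dot\sfp(h\sqrt s,s/2)\ud h$. By \eqref{eq:harnack}, both the operator norm and the $L^2$ norm of $\rho_s^{-1/2}\dot\sfp(h\sqrt s,s/2)\rho_s^{-1/2}$ are at most $C(1+|h|)$ times those of $\dot\sfp^\flat(0,s/2)$.
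\end{proof}

All of this is also used with $-X$ in place of $Z$. The center is then called $c$.

\subsection{Gaussian localization}\label{sec:loc}
To $A,B,C\in\calN$ we attach the kernels
\begin{gather*}
A(x,y)=e^{i(x+y)X}Ae^{i(x+y/2)Y},\qquad B(y,z)=e^{i(z+y/2)Y}Be^{i(y+z)Z},\\
C(z,x)=e^{ixZ}Ce^{izX}.
\end{gather*}
They satisfy $\tau(A(x,y)B(y,z)C(z,x))=\tau(e^{itX}Ae^{itY}Be^{itZ}C)$ with $t=x+y+z$.

We call $x,y,z$ \emph{vertices} and give them centers $a,b,c$. At scale $s$ the vertex $x$ carries the Gaussian $g_{\nu s}(x-a)$. It is \emph{narrow} if $\nu=1$ and \emph{wide} if $\nu=2$. Let $D=D_x$ be multiplication by $(x-a)/(\nu\sqrt s)$, so that $\partial_a$ multiplies the Gaussian by $D$. The same applies to $y$ and $z$, and $\E$ denotes integration against the Gaussians.

The \emph{localization} of a kernel $F(x,y)$ is the operator with kernel
\[
g_{\nu s}(x-a)^{1/2}F(x,y)\,g_{\nu's}(y-b)^{1/2}.
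\]
It lies in $\calN\bar\otimes\mathcal B(L^2(\R))$, whose trace we denote by $\Tr$. We denote it by $F$ again, except that the localizations of the three kernels above are written $\mathbf A,\mathbf B,\mathbf C$. We have $\|F\|^2\le\E\|F(x,y)\|^2$ and $\|F\|_2^2=\E\|F(x,y)\|_2^2$. For $\Delta\in\calN$,
\begin{equation}\label{eq:density}
\begin{aligned}
\|\Delta F\|_2^2&\le\|\Delta\|_2^2\,d_l(F),& d_l(F)&:=\|\E\,F(x,y)F(x,y)^*\|,\\
\|F\Delta\|_2^2&\le\|\Delta\|_2^2\,d_r(F),& d_r(F)&:=\|\E\,F(x,y)^*F(x,y)\|.
\end{aligned}
\end{equation}
Our kernels are bounded. Their localizations, even after multiplication by powers of $D$, are therefore smooth functions of the parameters with values in $L^2\cap L^\infty$. This justifies the differentiations of traces below.

Let $\iota=(g_s(x-a)/g_{2s}(x-a))^{1/2}\le2^{1/4}$. Multiplication by $\iota$ turns a wide vertex into a narrow one. With the narrow $D$, the functions $\iota D$ and $\chi:=\iota D\iota$ are bounded.

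After differentiating, we always evaluate at $a=c=0$ and integrate in $(b,s)$ against
\[
\mathrm d\mu=g_{vs}(b)\ud b\,\frac{\mathrm ds}s\quad\text{on }\R\times[s_0,s_1].\qquad\text{We write}\quad\nn{T}^2=\int\|T\|_2^2\ud\mu.
\]
Our estimates for positive integrands hold for every $v\ge1$, with constants that may depend on $v$ but not on $0<s_0<s_1<\infty$. By increasing $v$, we may therefore insert in them any power of $\langle b\rangle:=1+|b|/\sqrt s$. The heat equation gives
\begin{equation}\label{eq:FTC}
\int\big(\sds+\tfrac v2\partial_b^2\big)f\ud\mu=\Big[\int_\R f(b,s)g_{vs}(b)\ud b\Big]_{s=s_0}^{s=s_1}.
\end{equation}
Since $\int_0^\infty(\sqrt s\,t)^3e^{-2st^2}\mathrm ds/s$ is a nonzero multiple of $\sgn t$, we have, for $v=1$ and narrow vertices,
\begin{equation}\label{eq:rep}
\Lambda(A,B,C)=c_1\lim_{s_0\to0,\ s_1\to\infty}\int\Tr(\mathbf AD\mathbf BD\mathbf CD)\ud\mu.
\end{equation}
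The integrand equals $\Tr(\mathbf A\chi\mathbf B\chi\mathbf C\chi)$ with wide vertices.

Finally, we write $P(F)=FF^*(1+FF^*)^{-1}=F(1+F^*F)^{-1}F^*$. This is operator monotone in $FF^*$, and the second formula shows that
\begin{equation}\label{eq:iota}
\iota P(F)\iota\le\sqrt2\,P(\iota F).
\end{equation}
We use without comment that $\|S^*TS'\|_2$ is an increasing function of $SS^*$ and of $S'S'^*$.

\section{The weighted vertex estimate}\label{sec:vertex}
Let $\rho,\sfp,\sigma,\sfq\in\calN$ be positive and invertible, with $\sfp$ comparable to $\rho$ and $\sfq$ comparable to $\sigma$. Extend $\rho,\sfp$ using $Z$, with center $a$, and extend $\sigma,\sfq$ using $-X$, with center $c$. An \emph{edge} is a scalar multiple of one of the kernels
\begin{equation}\label{eq:edges}
\sigma^{-1/2}\sfq\,A(x,y),\qquad B(y,z)\,\sfp\rho^{-1/2},\qquad\rho^{-1/2}C(z,x)\sigma^{-1/2},
\end{equation}
or of its adjoint. Thus $\rho,\sfp$ sit at the vertex $z$ but move with the center of $x$, while $\sigma,\sfq$ sit at $x$ and move with the center of $z$. Put
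\[
\gamma_z(s)=\|\rho^{-1/2}\dot\rho\rho^{-1/2}\|_2+\|\rho^{-1/2}\dot\sfp\rho^{-1/2}\|_2,
\]
define $\gamma_x$ in the same way from $\sigma,\sfq$, and let $\gamma_y=0$.

\begin{defn}
For an edge $F$ with left vertex $l$ and right vertex $r$, let $\eta(F)^2=\gamma_l^2d_l(F)+\gamma_r^2d_r(F)$. We say that $F$ has \emph{size} at most $\mathfrak s$ and \emph{mass} at most $\mathfrak m$ if, for all choices of widths,
\[
\|F\|\le\mathfrak s\langle b\rangle,\qquad\|F\|_2^2\le\mathfrak m\langle b\rangle,\qquad\int_0^\infty\sup_b\frac{\eta(F)^2}{\langle b\rangle}\frac{\mathrm ds}s\le\mathfrak m.
\]
\end{defn}

\begin{prop}\label{prop:vertex}
Let $F_1,F_2$ be edges with the same left vertex and different right vertices, of size at most $\mathfrak s$ and mass at most $\mathfrak m$. Let $T=(F_1,F_2)$ be the row they form. For any choice of widths,
\[
\nn{P(T)^{1/2}DP(T)^{1/2}}^2\lesssim\mathfrak m\log^2(2+\mathfrak s).
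\]
If all four weights equal $1$, the logarithm can be omitted.
\end{prop}

\begin{proof}
Let $G=TT^*$, $R=(1+G)^{-1}$, $P=1-R$, $\phi(t)=t-\log(1+t)$ and
\[
\calE=\Tr\phi(TT^*)=\Tr\phi(T^*T),\qquad0\le\calE\le\|T\|_2^2.
\]
Number the common vertex $0$ and the right vertex of $F_j$ by $j$. Let $\partial_j$ be the derivative in the center of the Gaussian at vertex $j$, and let $\nu_j$ be its width. Put
\[
V_j=F_jDF_j^*,\qquad H_j=\|R^{1/2}V_jR^{1/2}\|_2^2,\qquad j=1,2.
\]
Define $H_0$ in the same way from $V_0=T^*DT$ and $(1+T^*T)^{-1}$. Then $H_0=\|P^{1/2}DP^{1/2}\|_2^2$. Let $H_j(\lambda)$ be these quantities for $T/\lambda$, and let $\eta=\eta(F_1)+\eta(F_2)$.

\emph{The heat identity.} We give the weights independent centers: $a'$ for $\rho,\sfp$ and $c'$ for $\sigma,\sfq$. The substitution $(x,y,a')\mapsto(x+h,y-h,a'+h)$ only conjugates the kernels \eqref{eq:edges} by fixed unitaries at the vertices, and so does $(z,y,c')\mapsto(z+h,y-h,c'+h)$. Therefore
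\begin{equation}\label{eq:sym}
(\partial_a+\partial_{a'})\calE=\partial_b\calE=(\partial_c+\partial_{c'})\calE.
\end{equation}

To differentiate the weights, fix a point and denote their values there by a subscript $\circ$. The energy is unchanged if $\sigma^{-1/2}$ is replaced by $k$ in the first kernel of \eqref{eq:edges} and by $k^*$ in the third, where $k^*k=\sigma^{-1}$. We take $k=S^{-1/2}\sigma_\circ^{-1/2}$, and set
\[
S=\sigma_\circ^{-1/2}\sigma\sigma_\circ^{-1/2},\qquad S'=\sigma_\circ^{-1/2}\sfq\,\sfq_\circ^{-1}\sigma_\circ^{1/2}.
\]
Varying the weights at $x$ then multiplies the two edges at $x$ by $S^{-1/2}S'$ and $S^{-1/2}$. At the fixed point we have $S=S'=1$, $\Box S=\Box S'=0$ and $\|\dot S\|_2+\|\dot S'\|_2\lesssim\gamma_x$. Hence $\partial_{c'}$ multiplies each edge at $x$ by some $\Delta\in\calN$ with $\|\Delta\|_2\lesssim\gamma_x$, while $\Box$, acting on these weights only, multiplies it by a sum of products $\Delta\Delta'$ of two such elements. The same holds at $z$.

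Write $\dot T$ for $\partial_{a'}T$ or $\partial_{c'}T$. By \eqref{eq:density}, $\|\dot T\|_2\lesssim\eta$, and so $\|R^{1/2}\dot GR^{1/2}\|_2\lesssim\eta$. The Hessian of $T\mapsto\Tr\phi(TT^*)$ on two such directions is thus $O(\eta^2)$. Its first derivative in the direction $\Delta\Delta'F_j$, $\Delta F_j\Delta'$ or $F_j\Delta\Delta'$ is also $O(\eta^2)$. For example,
\[
|\Tr(F_j^*P\Delta\Delta'F_j)|\le\|T^*\Delta\|_2\|\Delta'F_j\|_2\lesssim\eta^2,
\]
because $PF_jF_j^*P\le TT^*$. In particular $\partial_{a'}\partial_{c'}\calE=O(\eta^2)$.

The operator $TT^*$ is affine in the Gaussians at the vertices $1$ and $2$, and $T^*T$ is linear in the Gaussian at the vertex $0$. The chain rule now gives
\begin{equation}\label{eq:heat}
\sds\calE=\sum_{j=0}^2\frac{\nu_j}2(\partial_j^2\calE-H_j)+\frac12(\partial_{a'}^2+\partial_{c'}^2)\calE+O(\eta^2).
\end{equation}

\emph{The second derivatives.} By \eqref{eq:sym}, every second derivative of $\calE$ in the centers is a fixed linear combination of
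\[
\partial_1\partial_2\calE,\quad\partial_{a'}\partial_{c'}\calE,\quad\partial_{a'}\partial_a\calE,\quad\partial_{a'}\partial_b\calE,\quad\partial_{c'}\partial_c\calE,\quad\partial_{c'}\partial_b\calE.
\]
Indeed, the last five give all quadratic monomials in $\partial_b,\partial_{a'},\partial_{c'}$ except $\partial_b^2$, which the first one supplies. We have $|\partial_1\partial_2\calE|=|\Tr(RV_1RV_2)|\le\sqrt{H_1H_2}$.

In each of the last four derivatives, the weight and the Gaussian sit at different vertices. Suppose that the Gaussian is at $j\in\{1,2\}$. Then $\partial_j\calE=\Tr(PV_j)$. Its derivative in the weight is $\Tr(R\dot GRV_j)=O(\eta\sqrt{H_j})$, plus $2\re\Tr(P\Delta V_j)$ if the weight sits at the vertex $0$. Let $R_\lambda=(1+G/\lambda^2)^{-1}$ and $P_\lambda=1-R_\lambda$. Differentiating $R_\lambda V_jR_\lambda$ in $\lambda$ gives
\[
V_j=RV_jR+2\int_1^\infty\big(P_\lambda R_\lambda V_jR_\lambda+R_\lambda V_jR_\lambda P_\lambda\big)\frac{\mathrm d\lambda}\lambda.
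\]
Here $P_\lambda$ commutes with $P$, and
\[
\|R_\lambda V_jR_\lambda\|_2\le\lambda^2\sqrt{H_j(\lambda)},\qquad
\|P_\lambda\Delta\|_2+\|\Delta P_\lambda\|_2\lesssim\min(1,\|T\|/\lambda)\,\eta/\lambda.
\]
The mixed derivative is therefore bounded by a constant times
\begin{equation}\label{eq:mixed}
\eta\sqrt{H_j}+\eta\langle b\rangle\int_1^\infty\min(1,\mathfrak s/\lambda)\,\lambda\sqrt{H_j(\lambda)}\,\frac{\mathrm d\lambda}\lambda.
\end{equation}
If the Gaussian is at the vertex $0$, the same computation with $T^*$ in place of $T$, and with $\Delta$ acting on one entry of the column $T^*$, gives \eqref{eq:mixed} with $j=0$.

\emph{Absorption.} Let $\calH_j=\sup_{\lambda\ge1}\lambda^2\int H_j(\lambda)\ud\mu$ and $\calH=\calH_0+\calH_1+\calH_2$. These are finite, since the range of $s$ is compact. Apply \eqref{eq:heat} to $T/\lambda$, multiply by $\lambda^2$, and integrate using \eqref{eq:FTC}, \eqref{eq:mixed} and Cauchy--Schwarz. We obtain
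\[
\calH\lesssim\mathfrak m+\sqrt{\calH_1\calH_2}+\sqrt{\mathfrak m\calH}\,\log(2+\mathfrak s).
\]
If one of the edges is zero, this gives $\calH\lesssim\mathfrak m\log^2(2+\mathfrak s)$. In general $H_1$ can only increase when $F_2$ is replaced by zero, because $R$ increases, and likewise for $H_2$. Hence
\begin{equation}\label{eq:outer}
\calH_1+\calH_2\lesssim\mathfrak m\log^2(2+\mathfrak s),
\end{equation}
and the bound for $\calH_0$ follows. If the weights equal $1$, then $\eta=0$ and no logarithm appears.
\end{proof}

\begin{cor}\label{cor:vertex}
In the setting of Proposition \ref{prop:vertex} the following hold.
\begin{enumerate}
\item If $\mathfrak s\lesssim1$, then $\nn{F_j^*DF_k}^2\lesssim\mathfrak m$ for $j,k\in\{1,2\}$.
\item With wide vertices, $\nn{P(F_1)^{1/2}\chi P(F_2)^{1/2}}^2\lesssim\mathfrak m\log^2(2+\mathfrak s)$. The logarithm can be omitted if the weights equal $1$.
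\end{enumerate}
\end{cor}

\begin{proof}
For (1) use $F_jF_j^*\le(1+\|T\|^2)P(T)$. For (2) use \eqref{eq:iota} and the proposition with a narrow common vertex.
\end{proof}

The next lemma passes from vertices to cyclic traces. It takes the place of the mixed trace estimate of \cite{O2}. We write $F^\lambda=F1_{[0,\lambda]}(|F|)$.

\begin{lem}\label{lem:trace}
Let $F_1,F_2,F_3\in L^2\cap L^\infty$, with indices taken modulo $3$, and let $\lambda_j/2\le\lambda_j'\le\lambda_j$. Put $u_j=\|P(F_j^*/\lambda_j)^{1/2}\chi P(F_{j+1}/\lambda_{j+1})^{1/2}\|_2$. Then
\[
\big|\Tr(F_1^{\lambda_1}\chi F_2^{\lambda_2}\chi F_3^{\lambda_3}\chi)-\Tr(F_1^{\lambda_1'}\chi F_2^{\lambda_2'}\chi F_3^{\lambda_3'}\chi)\big|\lesssim\lambda_1\lambda_2\lambda_3\sum_{j\colon\lambda_j'\ne\lambda_j}u_{j-1}u_j.
\]
\end{lem}

\begin{proof}
Let $P_j=P(F_j/\lambda_j)^{1/2}$ and $P_j'=P(F_j^*/\lambda_j)^{1/2}$, and let $\Theta$ denote various operators of norm $O(1)$. By the polar decomposition, $F_j^{\lambda_j}-F_j^{\lambda_j'}=\lambda_jP_j\Theta P_j'$. Each of the two truncations of $F_j$ can be written both as $\lambda_jP_j\Theta$ and as $\lambda_j\Theta P_j'$. Change one factor at a time, and apply Cauchy--Schwarz at the two ends of that factor. The remaining $\chi$ is bounded.
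\end{proof}

\section{The local $L^2$ estimate}\label{sec:local}
In this section all weights equal $1$, so that the mass of an edge is its squared $L^2$ norm. We first show that a contractive edge contributes almost nothing to the vertex estimate, however large its mass.

\begin{lem}\label{lem:min}
Let $F_1,F_2$ be as in Proposition \ref{prop:vertex}, with masses at most $n$ and $n'\ge n$. Suppose that the kernel of $F_2$ has norm at most $1$. With wide vertices, and for every $\eps>0$,
\[
\nn{P(F_1)^{1/2}\chi P(F_2)^{1/2}}^2\lesssim_\eps n(n'/n)^\eps.
\]
\end{lem}

\begin{proof}
By \eqref{eq:iota} it suffices to bound $\nn{P(F_1)^{1/2}DF_2}^2$ with a narrow common vertex. Let $G_j=F_jF_j^*$, and for $0\le t\le1$ let $R_t=(1+G_1+tG_2)^{-1}$ and $P_t=1-R_t$. Note that $tG_2\le2P_t$.

Fix an integer $k\ge1$ and let $\phi(x)=\int_0^x(r/(1+r))^{2k}\ud r$. This function is convex and $\phi(x)\le\min(x,x^{2k+1})$. Hence $\calE=\Tr\phi(G_1+tG_2)\lesssim n+t^{2k+1}n'$. The Hessian of $\Tr\phi$ is the nonnegative form
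\[
V\mapsto\sum_{j=0}^{2k-1}\Tr(P_t^jR_tVR_tP_t^{2k-1-j}V)\le2k\Tr(R_tVR_tV).
\]
The identity \eqref{eq:heat} holds with the corresponding Hessians $H_0,H_1,H_2$, and without the terms involving weights. All second derivatives of $\calE$ equal $\partial_1\partial_2\calE$, which is at most $\sqrt{H_1H_2}$ in modulus. By \eqref{eq:outer} for the single edge $F_1$, we have $\int H_1\ud\mu\lesssim n$. Absorbing $H_2$, we get $\int H_0\ud\mu\lesssim n+t^{2k+1}n'$. Since
\[
H_0=\sum_{j=0}^{2k-1}\Tr(P_t^{j+1}DP_t^{2k-j}D)\ge\|P_t^kDP_t^{1/2}\|_2^2,
\]
it follows that $\nn{P_t^kDF_2}^2\lesssim n/t+t^{2k}n'$.

We now extrapolate to $t=0$. The $j$th derivative of $P_t$ is $\pm j!(R_tG_2)^jR_t$, and $G_2R_t=G_2-G_2P_t$. So every term of the $k$th derivative of $P_t^k$ is a bounded operator times $P_t$ or $G_2$, and hence a bounded operator times $P_1^{1/2}$. For $t\le1/k$ this gives
\[
\sum_{j=0}^k(-1)^j\binom kjP_{jt}^k=t^k\Theta P_1^{1/2},\qquad\|\Theta\|\lesssim_k1.
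\]
Proposition \ref{prop:vertex} gives $\nn{P_1^{1/2}DF_2}^2\lesssim n'$. Choosing $t=k^{-1}(n/n')^{1/(2k+1)}$, we conclude that
\[
\nn{P(F_1)^kDF_2}^2\lesssim n/t+t^{2k}n'\lesssim n(n'/n)^{1/(2k+1)}.
\]
Finally, let $4^Jn\le n'<4^{J+1}n$. By the spectral theorem,
\[
P(F_1)\lesssim_k\sum_{j=0}^J4^{-j}P(2^jF_1)^{2k}+4^{-J}P(2^JF_1).
\]
Apply the last estimate to each $2^jF_1$, apply Proposition \ref{prop:vertex} to the final term, and take $k$ large.
\end{proof}

\begin{proof}[Proof of the first bound in Theorem \ref{thm:restricted}]
Let $F_1,F_2,F_3$ be $\mathbf A,\mathbf B,\mathbf C$ with wide vertices, and let $N_j$ be the bound for the corresponding rank. For $n=n_1,4n_1,16n_1,\dots$ put $\lambda_j(n)=\min(1,\sqrt{N_j/n})$. The cyclic trace of the operators $F_j^{\lambda_j(n)}$ is the integrand of \eqref{eq:rep} when $n=n_1$, and it tends to zero as $n\to\infty$.

Apply Lemma \ref{lem:trace} to each step from $n$ to $4n$. If $\lambda_j$ changes in this step, then $F_j/\lambda_j(n)$ has mass at most $4n$. Each of the other two normalized edges either has mass at most $4n$, or is contractive and has mass at most $n_3$. By Corollary \ref{cor:vertex} and Lemma \ref{lem:min}, $\int u_{j-1}u_j\ud\mu\lesssim n(n_3/n_1)^\eps$. It remains to note that
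\[
\sum_nn\,\lambda_1(n)\lambda_2(n)\lambda_3(n)\lesssim n_1^{1/2}n_2^{1/2}\big(1+\log(n_3/n_1)\big).\qedhere
\]
\end{proof}

\section{The estimate beyond local $L^2$}\label{sec:beyond}
After a cyclic permutation and a rescaling of the trace, we may assume that $\rk C\le n_1=1$. Let $e$ and $e'$ be the left and right supports of $C$. Lemma \ref{lem:RdF} gives a weight $w\ge e$ for the generator $Z$ and a weight $w'\ge e'$ for the generator $-X$. We write $\lessapprox$ for an inequality up to a factor $C_\eps M^{C\eps}$, where $C$ is absolute.

\begin{prop}\label{prop:core}
Let $1\le N\le M$. Suppose that $\rk A\lesssim M^{1+\eps}$, $\rk B\lesssim N^{1+\eps}$ and
\[
A^*(1+Mw')A\le2,\qquad B(1+Nw)B^*\le2.
\]
Then $|\Lambda(A,B,C)|\lessapprox M^{1/3}$.
\end{prop}

\begin{proof}[Proof of the second bound in Theorem \ref{thm:restricted}]
We may assume that $n_3$ is a power of two. Split $B$ by multiplying it on the right with the spectral projections of $w$ for the intervals
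\[
(1,\infty),\qquad\big(\tfrac1{2N},\tfrac1N\big]\ \text{ with }N=1,2,4,\dots,n_3/2,\qquad\big[0,\tfrac1N\big]\ \text{ with }N=n_3.
\]
Split $A$ in the same way on the left, using $w'$. The pieces belonging to $(1,\infty)$ have rank $O(1)$, so they are handled by the first bound. The other pieces satisfy the hypotheses of Proposition \ref{prop:core} by Chebyshev's inequality, after the reflection \eqref{eq:reflect} if $M<N$. There are $O(\log^2(2n_3))$ pairs of pieces.
\end{proof}

The rest of this section proves Proposition \ref{prop:core}.

\subsection{Step I: sizes and masses}
Put
\[
L=M^{2/3},\qquad\rho=1+Nw,\qquad\sigma=1+Lw'.
\]
Basic weights and small coefficients refer to $(\rho,N)$ at the vertex $z$ and to $(\sigma,L)$ at the vertex $x$. For basic weights $\sfp,\sfq$ consider the edges
\begin{gather*}
\calA=M^{-1/2}\sigma^{-1/2}\sfq\,A(x,y),\qquad\calB=N^{-1/2}B(y,z)\,\sfp\rho^{-1/2},\\
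\calK=\rho^{-1/2}C(z,x)\sigma^{-1/2}.
\end{gather*}
We claim that all three have mass $\lessapprox1$, and that their sizes are at most constant multiples of
\[
\delta_A=M^{-1/2},\qquad\delta_B=N^{-1/2},\qquad\delta_K=(LN)^{-1/2}.
\]

By Lemma \ref{lem:small}, $\int\gamma_z^2\,\mathrm ds/s\lessapprox N$ and $\int\gamma_x^2\,\mathrm ds/s\lessapprox L$. The operator $B(y,z)\rho_sB(y,z)^*$ is unitarily equivalent to $B\rho(y+z,s)B^*$. By \eqref{eq:harnack} its norm is $O(1+|y+z|/\sqrt s)$, and its rank is $\lessapprox N$. This proves the claim for $\calB$. The argument for $\calA$ is the same, since $L\le M$.

For $\calK$ we have $\|\calK\|_2\le1$. By \eqref{eq:harnack},
\[
\E\,e^{ixZ}ee^{-ixZ}\lesssim\rho_s/N,\qquad\E\,e^{-izX}e'e^{izX}\lesssim\sigma_s/L.
\]
Since $C=eCe'$, this gives $d_l(\calK)\lesssim1/N$ and $d_r(\calK)\lesssim1/L$. By Cauchy--Schwarz in $(x,z)$ it also gives $\|\calK\|\lesssim\delta_K$, with no factor $\langle b\rangle$. The claim follows. We record that
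\begin{equation}\label{eq:numerology}
\delta_A,\delta_K\le\delta_B,\qquad\sqrt{MN}\sqrt{\delta_B\delta_K}=M^{1/2}L^{-1/4}=M^{1/3}.
\end{equation}

\subsection{Step II: covariant derivatives}
Let $\Gamma=\rho^{-1/2}\dot\rho\rho^{-1/2}$ and $\Gamma'=\sigma^{-1/2}\dot\sigma\sigma^{-1/2}$. With $x$ and $z$ narrow, define
\[
\nabla\calK=\calK D_x-\Gamma\calK,\qquad\nabla'\calK=D_z\calK-\calK\Gamma'.
\]
Both have norm $O(\delta_K)$, because $\Gamma$, $\Gamma'$ and $\iota D$ are bounded. The gain over the local $L^2$ estimate comes from the following lemma.

\begin{lem}\label{lem:cov}
For either width of $y$, we have $\nn{(\nabla\calK)\calA}^2\lessapprox\delta_A\delta_K$ and $\nn{\calB\,\nabla'\calK}^2\lessapprox\delta_B\delta_K$.
\end{lem}

\begin{proof}
We prove the first bound. The proof uses only the sizes and masses, so the second follows by reflection. Let $J=\sigma^{-1}\sfq$ and $f(z,y)=\int C(z,x)JA(x,y)g_s(x-a)\ud x$. Consider
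\[
\calE=\|\calK\calA\|_2^2=M^{-1}\,\E\,\tau(f^*\rho^{-1}f)\lessapprox\delta_A\delta_K\langle b\rangle^2.
\]
As in \eqref{eq:sym}, $\calE$ depends on the centers only through $a+b+c$. By \eqref{eq:quotient},
\[
\dot J=\sigma^{-1/2}\Delta\sigma^{1/2}J,\qquad\Box J=\sigma^{-1/2}\Gamma'\Delta\sigma^{1/2}J,
\]
where $\Delta=\sigma^{-1/2}\dot\sfq\,\sfq^{-1}\sigma^{1/2}-\Gamma'$ satisfies $\|\Delta\|_2\lesssim\gamma_x$. Apply the second identity of \eqref{eq:quotient} to the factors with center $a$, and the product rule to those with center $c$. If $\nu$ is the width of $y$, we obtain
\begin{align*}
\sds\calE={}&\tfrac12(\partial_a^2+\nu\partial_b^2+\partial_c^2)\calE-\|(\nabla\calK)\calA\|_2^2-\|\calK\Delta\calA\|_2^2\\
&+2\re\Tr(\calK^*\calK\Gamma'\Delta\calA\calA^*)-2\re\Tr(\calK^*D_z\calK\,\Delta\calA\calA^*).
\end{align*}
Every second derivative in the centers equals
\[
\partial_b\partial_c\calE=\Tr(\calK^*D_z\calK\,\calA D_y\calA^*)+2\re\Tr(\calK^*\calK\Delta\,\calA D_y\calA^*).
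\]
Corollary \ref{cor:vertex}(1), applied to $\calK/\delta_K$ and to $\calA/\delta_A$, gives
\[
\nn{\calK^*D_z\calK}\lessapprox\delta_K,\qquad\nn{\calA D_y\calA^*}\lessapprox\delta_A.
\]
By \eqref{eq:density} and the mass bounds, $\nn{\calK\Delta}+\nn{\calK\Gamma'}+\nn{\Delta\calA}\lessapprox1$. Each of the four traces above therefore has $L^1(\mu)$ norm $\lessapprox\delta_A\delta_K$. Now use \eqref{eq:FTC}.
\end{proof}

\subsection{Step III: negligible terms}
For any coefficients $\sfp(a,s)$ at $z$ and $\sfq(c,s)$ at $x$, define, with narrow vertices,
\[
W[\sfp,\sfq]=\Tr(\mathbf A\mathbf B\,\sfp\rho^{-1}\mathbf C\sigma^{-1}\sfq).
\]
This depends on the centers only through $a+b+c$, and we write $\theta$ for the normalized derivative in that variable. Set
\[
\omega W[\sfp,\sfq]=W[\dot\sfp,\sfq],\quad\omega'W[\sfp,\sfq]=W[\sfp,\dot\sfq],\quad\nabla=\theta-\omega,\quad\nabla'=\theta-\omega'.
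\]
These operations commute. The operation $\nabla$ is $\partial_a$ with $\sfp$ held fixed, so it replaces $\calK$ by $\nabla\calK$. Likewise $\nabla'$ is $\partial_c$ with $\sfq$ held fixed. For bounded coefficients, Step I and \eqref{eq:numerology} give
\begin{equation}\label{eq:single}
|W[\sfp,\sfq]|\lessapprox\sqrt{MN}\,\delta_K\langle b\rangle\le M^{1/3}\langle b\rangle.
\end{equation}
We call a function $f$ \emph{negligible} if $\int|f|\ud\mu\lessapprox M^{1/3}$.

\begin{lem}\label{lem:neg}
Let $\sfp\in\{\rho,\wt\rho\}$ and $\sfq\in\{1,\sigma,\wt\sigma\}$. Let $\sfr$ and $\sfr'$ be small coefficients at $z$ and at $x$. The following are negligible:
\begin{enumerate}
\item[(a)] $\nabla W[\sfr,\sfq]$ and $\nabla'W[\sfp,\sfr']$;
\item[(b)] $W[\sfr,\sfr']$, $\nabla W[\sfr,\sfr']$ and $\nabla'W[\sfr,\sfr']$;
\item[(c)] $\theta\nabla\nabla'W[\sfp,\sfq]$;
\item[(d)] $\theta W[\sfr,\sigma-1]$ and $\theta W[\sfr,\wt\sigma]$.
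\end{enumerate}
\end{lem}

\begin{proof}
In (a) and (c) we may assume by linearity that $\sfp,\sfq$ are basic weights. Let $\calA_0,\calB_0$ be the edges for $\sfq=\sigma$ and $\sfp=\rho$. By \eqref{eq:density} and Step I,
\[
\nn{\calB_0\sfr^\flat}+\nn{\sfr^\flat\calK}+\nn{\sfr'^\flat\calA_0}\lessapprox1.
\]

(a) We have $\nabla W[\sfr,\sfq]=\sqrt{MN}\Tr(\calB_0\sfr^\flat(\nabla\calK)\calA)$. Use Lemma \ref{lem:cov} and \eqref{eq:numerology}. The other term is symmetric.

(b) These terms are $O(\sqrt{MN}\,\delta_K\|\calB_0\sfr^\flat\|_2\|\sfr'^\flat\calA_0\|_2)$.

(c) With $\calK$ narrow, let
\[
\Xi=\iota\big(D_z\nabla\calK-(\nabla\calK)\Gamma'\big)\iota=\iota\big((\nabla'\calK)D_x-\Gamma\nabla'\calK\big)\iota.
\]
With $\calA,\calB$ wide, the term in question is $\sqrt{MN}\Tr(\calA\chi\calB\,\Xi)$. By Lemma \ref{lem:cov} and \eqref{eq:numerology},
\[
\nn{\Xi\calA}^2+\nn{\calB\,\Xi}^2\lessapprox\delta_B\delta_K.
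\]
Put $U(\lambda)=\Tr(\calA^\lambda\chi\calB^\lambda\Xi)$ and $u(\lambda)=\|P(\calA^*/\lambda)^{1/2}\chi P(\calB/\lambda)^{1/2}\|_2$. Corollary \ref{cor:vertex}(2) gives
\[
\int\lambda^2u(\lambda)^2\ud\mu\lessapprox\log^2(2+1/\lambda).
\]
We have $\calA^\lambda-\calA^{\lambda/2}=\calA\Pi$ and $\calB^\lambda-\calB^{\lambda/2}=\Pi'\calB$ for projections $\Pi\le5P(\calA^*/\lambda)$ and $\Pi'\le5P(\calB/\lambda)$. Hence
\[
|U(\lambda)-U(\lambda/2)|\lesssim\lambda u(\lambda)\big(\|\Xi\calA\|_2+\|\calB\,\Xi\|_2\big).
\]
The left side vanishes unless $\lambda\lesssim\langle b\rangle$, so we may insert the factor $\min(1,\langle b\rangle/\lambda)$ on the right. Let $\lambda_0$ be a constant multiple of $\delta_K$ that bounds $\|\calK\|$. Summing over $\lambda=2^j\lambda_0$, $j\ge1$, we get
\[
\int|\Tr(\calA\chi\calB\,\Xi)-U(\lambda_0)|\ud\mu\lessapprox\sqrt{\delta_B\delta_K}.
\]
In $U(\lambda_0)$ write $\Xi=\chi\calK\chi+\Xi_1$, now with $\calK$ wide. Then $\|\Xi_1\|_2\lesssim\|\Gamma\calK\|_2+\|\calK\Gamma'\|_2$, so $\nn{\Xi_1}\lessapprox1$. The contribution of $\Xi_1$ is $O(\lambda_0^2u(\lambda_0)\|\Xi_1\|_2)$, which has integral $\lessapprox\delta_K$. For $\chi\calK\chi$ we apply Lemma \ref{lem:trace} with $\lambda_1=\lambda_2=\lambda_3=2^{-j}\lambda_0$, $j\ge0$, and Corollary \ref{cor:vertex}(2) at all three vertices. The integral is
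\[
\lessapprox\sum_{j\ge0}2^{-j}\lambda_0\log^2(2+2^j/\lambda_0)\lessapprox\delta_K.
\]
By \eqref{eq:numerology}, this proves (c).

(d) Let $\sfq$ be $\sigma-1$ or $\wt\sigma$, and let $\varsigma=1+Mw'$. Since $\pm\sfq\lesssim Lw'$, we have $\|\sigma^{-1/2}\sfq\,\varsigma^{-1/2}\|\lesssim\sqrt{L/M}$. Computing $\theta$ as $\partial_b$, we get
\[
|\theta W[\sfr,\sfq]|\lesssim\sqrt{L/M}\;\|\varsigma^{1/2}\mathbf AD_y\mathbf B\rho^{1/2}\|_2\,\|\sfr^\flat\calK\|_2.
\]
By Step I with $M$ in place of $L$, the edges $\varsigma^{1/2}A(x,y)$ and $B(y,z)\rho^{1/2}$ have size $O(1)$ and mass $\lessapprox M$. By Corollary \ref{cor:vertex}(1), the integral is $\lessapprox\sqrt L=M^{1/3}$.
\end{proof}

\subsection{Step IV: integration by parts}
From now on $v=1$, and $f\sim g$ means $|\int(f-g)\ud\mu|\lessapprox M^{1/3}$. If $f$ is negligible, then $\theta^jf\sim0$ for each $j\ge0$, since integration by parts in $b$ only produces a polynomial in $b/\sqrt s$. Let $\sfp,\sfq$ be as in Lemma \ref{lem:neg}. If $\sfr$ and its derivatives are small, part (a) gives
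\begin{equation}\label{eq:move}
\theta^jW[\sfr,\sfq]\sim\omega^jW[\sfr,\sfq],
\end{equation}
and the symmetric statement holds at the other vertex. For $k=3,4$ we have
\[
\theta^k=\theta^{k-2}\nabla\nabla'+\theta^{k-1}\omega+\theta^{k-1}\omega'-\theta^{k-2}\omega\omega'.
\]
So (b), (c), \eqref{eq:move} and Lemma \ref{lem:small} imply
\begin{equation}\label{eq:split}
\theta^kW[\sfp,\sfq]\sim\omega^kW[\sfp,\sfq]+\omega'^kW[\sfp,\sfq],\qquad k=3,4.
\end{equation}

For arbitrary coefficients $\sfp,\sfq$, the first identity of \eqref{eq:quotient} gives
\begin{equation}\label{eq:Wheat}
\begin{split}
\sds W[\sfp,\sfq]={}&\tfrac32\theta^2W[\sfp,\sfq]+W[\Box\sfp,\sfq]+W[\sfp,\Box\sfq]\\
&-\nabla W[\dot\sfp-\sfp\rho^{-1}\dot\rho,\sfq]-\nabla'W[\sfp,\dot\sfq-\dot\sigma\sigma^{-1}\sfq].
\end{split}
\end{equation}
We use this twice. First take $\sfp,\sfq$ as in Lemma \ref{lem:neg}. Then $\Box\sfp=\Box\sfq=0$, and the second line is negligible by (a). By \eqref{eq:single}, the boundary terms in \eqref{eq:FTC} are $\lessapprox M^{1/3}$ for $f=W$, and also for $f=\theta^2W$ after integration by parts in $b$. These two choices give $2\theta^2W\sim0$ and $\theta^2W+2\theta^4W\sim0$. Thus $\theta^4W\sim0$, and \eqref{eq:split} yields
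\begin{equation}\label{eq:even}
\omega^4W[\sfp,\sfq]\sim-\omega'^4W[\sfp,\sfq].
\end{equation}

The second use trades a third derivative of the weight for a fourth derivative of its Hilbert transform. Choose $c_2$ so that $\int_0^\infty(r^2-c_2r^3)e^{-2r^2}\ud r=0$, and let
\[
m(t)=-ie^{3t^2/2}\int_0^t(r^2-c_2|r|^3)e^{-2r^2}\ud r,\qquad\sfr=m[\rho].
\]
For each $j\ge0$, the function $t^{j-1}e^{t^2/4}m(t)$ is $C^2$ and piecewise smooth, and its derivatives up to order three are integrable. Its Fourier transform is therefore $O((1+|h|)^{-3})$. By Lemma \ref{lem:small}, $\sfr$ and its derivatives are small. Moreover
\[
tm'(t)-\tfrac32t^2m(t)=-i\big(t^3-c_2\sgn(t)t^4\big)e^{-t^2/2},
\]
which says that $\Box\sfr+2\partial_a^2\sfr=\partial_a^3\rho-c_2\partial_a^4\wt\rho$. Apply \eqref{eq:FTC} and \eqref{eq:Wheat} to $W[\sfr,\sfq]$. The second line of \eqref{eq:Wheat} is negligible by (a) and (b), so $2\theta^2W[\sfr,\sfq]+W[\Box\sfr,\sfq]\sim0$. With \eqref{eq:move}, and the symmetric argument at $x$, we obtain
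\begin{equation}\label{eq:odd}
\omega^3W[\rho,\sfq]\sim c_2\,\omega^4W[\wt\rho,\sfq],\qquad\omega'^3W[\sfp,\sigma]\sim c_2\,\omega'^4W[\sfp,\wt\sigma].
\end{equation}

\subsection{Synthesis of Steps I--IV}
The integrand of \eqref{eq:rep} is $\theta^3W[\rho,\sigma]$. By \eqref{eq:split},
\[
\theta^3W[\rho,\sigma]\sim\omega^3W[\rho,1]+\omega^3W[\rho,\sigma-1]+\omega'^3W[\rho,\sigma].
\]
By \eqref{eq:odd}, \eqref{eq:even}, \eqref{eq:move} and Lemma \ref{lem:neg}(d),
\begin{align*}
\omega^3W[\rho,1]&\sim c_2\,\omega^4W[\wt\rho,1]\sim-c_2\,\omega'^4W[\wt\rho,1]=0,\\
\omega^3W[\rho,\sigma-1]&\sim\theta W[\partial_a^2\rho,\sigma-1]\sim0,\\
\omega'^3W[\rho,\sigma]&\sim c_2\,\omega'^4W[\rho,\wt\sigma]\sim-c_2\,\omega^4W[\rho,\wt\sigma]\sim-c_2\,\theta W[\partial_a^3\rho,\wt\sigma]\sim0.
\end{align*}
All bounds are uniform in $s_0$ and $s_1$. This proves Proposition \ref{prop:core}, and with it Theorem \ref{thm:restricted}.\qed

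\section{Interpolation and transference}
We write $\|\cdot\|_{2\cap q}=\max(\|\cdot\|_2,\|\cdot\|_q)$.

\begin{prop}\label{prop:interp}
\begin{enumerate}
\item Under \eqref{eq:holder} and \eqref{eq:hex}, $|\Lambda(A_1,A_2,A_3)|\lesssim\prod_j\|A_j\|_{p_j}$.
\item For $3/2<p\le2$ there is $q\in(6,\infty)$ such that
\[
|\Lambda(A_1,A_2,A_3)|\lesssim\|A_1\|_{2\cap q}\|A_2\|_p\|A_3\|_{2\cap q}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha_j(N)$ be the generalized singular value of $A_j$ at $N\in2^{\mathbb Z}$. Cutting $|A_j|$ at these values, we write $A_j=\sum_N\alpha_j(N)A_{j,N}$, where $A_{j,N}$ is a contraction of rank at most $2N$. For a triple $N_1,N_2,N_3$, let $n_1\le n_2\le n_3$ be its rearrangement and let $I=|\Lambda(A_{1,N_1},A_{2,N_2},A_{3,N_3})|$.

(1) Condition \eqref{eq:hex} implies that $t/p_j+1/p_k>\min(t/2,1/3)$ for all $0\le t\le1$ and $j\ne k$, as one checks at $t=0,\frac23,1$. Writing $n_2/n_1=(n_3/n_1)^t$, we see from Theorem \ref{thm:restricted} that $I\lesssim(n_1/n_3)^\delta\prod_jN_j^{1/p_j}$ for some $\delta>0$. We also have $\sum_NN\alpha_j(N)^{p_j}\lesssim\|A_j\|_{p_j}^{p_j}$. Sum with H\"older's inequality for fixed ratios $N_j/N_k$, and then sum over the ratios.

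(2) Choose $0<\delta\le1/12$ with $1/p+3\delta\le2/3$, and put $\kappa=2/3-\delta$. Theorem \ref{thm:restricted} gives $I\lesssim n_1^\kappa n_3^{1-\kappa}$. Let $\vartheta=1/p\pm\delta$, so that $1-\kappa\le\vartheta\le\kappa-\delta$. If $N_2$ is the largest of the three, then $I\lesssim N_2^\vartheta(N_1N_3)^{(1-\vartheta)/2}$. If $N_1$ is the largest, then $I\lesssim N_1^{1-\kappa}N_2^\vartheta N_3^{\kappa-\vartheta}$, and similarly for $N_3$. In all cases the exponents of $N_1$ and $N_3$ lie in $[\delta,\frac12-\delta]$. Hence
\[
I\lesssim\min(N_2^{1/p+\delta},N_2^{1/p-\delta})\prod_{j=1,3}\max(N_j^\delta,N_j^{1/2-\delta}).
\]
Since $\alpha_j(N)\le N^{-1/r}\|A_j\|_r$ for every $r$, the sum converges geometrically when $q>1/\delta$.
\end{proof}

We pass to Fourier multipliers by the usual Toeplitz argument, compare \cite{NR,CKV}.

\begin{lem}\label{lem:transfer}
Let $\calM$ have finite trace, let $H=\sum_hhE_h\in\calM$ be self-adjoint with finite spectrum, and let $f_1,f_2,f_3$ be $\calM$-valued trigonometric polynomials on $\T^d$. Then
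\begin{equation}\label{eq:periodic}
\sum_h\sum_{\xi_1+\xi_2+\xi_3=0}\sgn\Big(h+\sum_j\beta_j\cdot\xi_j\Big)\tau\big(E_h\widehat f_1(\xi_1)\widehat f_2(\xi_2)\widehat f_3(\xi_3)\big)
\end{equation}
satisfies both bounds of Proposition \ref{prop:interp}, with the norms of $f_j$ taken in $L^\infty(\T^d)\bar\otimes\calM$.
\end{lem}

\begin{proof}
Let $\calN$ be the algebra of $\calM$-valued matrices indexed by $\{1,\dots,K\}^d$, with the trace divided by $K^d$. Put $A_j=(\widehat f_j(n-n'))_{n,n'}$. The map $f_j\mapsto A_j$ is unital, completely positive and trace preserving, so it contracts every $L^p$ norm. Let $X,Y,Z$ be diagonal, with entries $H+(\beta_1-\beta_3)\cdot n$, $(\beta_2-\beta_1)\cdot n$ and $(\beta_3-\beta_2)\cdot n$. Then $\Lambda(A_1,A_2,A_3)$ converges to \eqref{eq:periodic} as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BHT}]
The form \eqref{eq:form} is $i\pi$ times the multiplier form with symbol $\sgn(\sum_j\beta_j\cdot\xi_j)$. By continuity in the Schwartz topology, we may assume that the $\widehat f_j$ have compact support. Periodize the $f_j$ with period $K$, rescale, and apply Lemma \ref{lem:transfer} in $e\calM e$ with $H=0$. As $K\to\infty$, the periodic forms are Riemann sums that converge to the multiplier form. The norms over a period converge to the norms on $\R^d$, and the powers of $K$ cancel by \eqref{eq:holder}.
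\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Carleson}]
Write $\tau$ also for the trace of $L^\infty(\T)\bar\otimes\calM$. For (1) let $E=L^{p'}$. Since (1) implies (2) for $p>2$, in (2) we may assume that $p\le2$, and we let $E=L^1\cap L^{q/2}$ with $q$ from Proposition \ref{prop:interp}. We claim that for finitely many positive $y_k\in E$, signs $\epsilon_k$ and integers $n_k\ge0$,
\begin{equation}\label{eq:dual}
\sum_k\epsilon_k\tau(y_kS_{n_k}f)\le C\|f\|_p\Big\|\sum_ky_k\Big\|_E.
\end{equation}
In a matrix algebra over $\calM$, with matrix units $e_{jk}$, take
\[
f_1=\sum_k\epsilon_ke_{k0}\otimes y_k^{1/2},\quad f_2=e_{00}\otimes f,\quad f_3=\sum_ke_{0k}\otimes y_k^{1/2},\quad H=\sum_k(n_k+\tfrac12)e_{kk}.
\]
The left side of \eqref{eq:dual} is the average of the forms \eqref{eq:periodic} for $d=1$ and $\beta=(0,\pm1,0)$. Moreover $\|f_1\|_r^2=\|f_3\|_r^2=\|\sum_ky_k\|_{r/2}$. The triple $(2p',p,2p')$ satisfies \eqref{eq:hex} when $p>5/3$. So \eqref{eq:dual} follows from Lemma \ref{lem:transfer}, after approximating $f$ and the $y_k^{1/2}$ by trigonometric polynomials with values in a corner of finite trace.

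For $y\in E_+$, let $\Phi(y)$ be the supremum of the left side of \eqref{eq:dual} over all choices with $\sum_ky_k=y$. This function is superadditive, positively homogeneous, and at most $C\|f\|_p\|y\|_E$. By the Hahn--Banach theorem there is a self-adjoint $w\in E^*$, of norm at most $C\|f\|_p$, with $\Phi(y)\le\tau(wy)$ on $E_+$. Thus $\pm S_nf\le w$ for all $n$. This proves (1).

In case (2) we get $w=w_1+w_2$ with self-adjoint summands and $\|w_1\|_{(q/2)'}+\|w_2\|_\infty\le2C\|f\|_p$. The spectral projection of $|w_1|$ for $[0,2C\|f\|_p]$ proves the claim for $t=1$. Replacing the trace by $\tau/t$ gives the general case.

For the convergence we may again assume that $f=f^*$. Choose self-adjoint trigonometric polynomials $f_k$ with $\|f-f_k\|_p\le4^{-k}$. Apply (2) and Chebyshev's inequality to $f-f_k$ with $2^{-k}t$ in place of $t$, and let $e$ be the intersection of all the resulting projections. Then $\tau(1-e)\lesssim t$. Since $S_nf_k=f_k$ for large $n$, we have $\limsup_n\|e(S_nf-f)e\|_\infty\lesssim t^{-1/p}2^{-k}$ for every $k$.
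\end{proof}

\section{General multipliers singular along a line}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By cyclicity of the trace we may assume that $p_3<2$. Let $\gamma$ be a unit vector with $\gamma_1+\gamma_2+\gamma_3=0$ and $\beta\cdot\gamma=0$. For $N=1,2,4,\dots$, let $(u_{jk})_{N<j,k\le2N}$ be a unitary matrix with $|u_{jk}|=N^{-1/2}$. Put $R_j=16^Nj$ and
\[
\xi_{jk}=R_j\gamma+4^k(0,-1,1),\qquad\text{so that}\quad\beta\cdot\xi_{jk}=4^k(\beta_3-\beta_2).
\]
If $c=c(\beta)>0$ is small, the discs of radius $2c4^k$ about these points, over all $N$, are pairwise disjoint, and $|\beta\cdot\xi|$ is comparable to $4^k$ on each of them. A sum of rescaled bump functions therefore gives a multiplier $m$ that satisfies \eqref{eq:class} and equals $\sqrt N\,\overline{u_{jk}}$ within distance $c4^k$ of $\xi_{jk}$.

Fix a Schwartz function $\psi$ with $\int\psi^3\ne0$ and with $\widehat\psi$ supported in $[-c,c]$. For fixed $N$ define
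\begin{gather*}
f_1(x)=\psi(x)\sum_je^{iR_j\gamma_1x}e_{jj},\qquad f_2(x)=\psi(x)\sum_{j,k}e^{i(R_j\gamma_2-4^k)x}u_{jk}e_{jk},\\
f_3(x)=\frac{\psi(x)}N\sum_{j,k}e^{i(R_j\gamma_3+4^k)x}e_{kj}.
\end{gather*}
Apart from the factor $\psi(x)$, the first two are unitary $N\times N$ matrices, and the third has rank one and norm one. The product of the three norms is thus a constant times $N^{1/p_1+1/p_2}=N^{1-1/p_3}$. On the other hand, $\Lambda_m(f_1,f_2,f_3)$ is a fixed nonzero multiple of
\[
\frac1N\sum_{j,k}\sqrt N\,|u_{jk}|^2=N^{1/2}.
\]
Since $1-1/p_3<1/2$, the form is unbounded.
\end{proof}

\end{document}
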